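\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\x}{\mathbf x}

\begin{document}

\title{Bounds for scarring of eigenfunctions on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a semiclassical measure on a compact hyperbolic surface, which need not be arithmetic. Let $\beta$ be the weight of the Liouville measure in $\mu$, and let $h$ denote the entropy of the ergodic components of $\mu$. We show that
$$
\beta\geq \tfrac54\int_{\{h<1/5\}}(1-h)\,d\mu .
$$
In particular the components of entropy zero, which include all the closed geodesics, carry at most $4/9$ of the mass. For quantum cat maps the proportion $1/2$ is known to occur.
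\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\backslash\mathbb H$ be a compact hyperbolic surface, and let $X=\Gamma\backslash\mathrm{PSL}_2(\R)$ be its unit tangent bundle. A semiclassical measure $\mu$ is a weak limit of the microlocal lifts of normalized Laplace eigenfunctions, as the eigenvalue tends to infinity. It is a probability measure on $X$, invariant under the geodesic flow. Rudnick and Sarnak \cite{RS} conjectured that $\mu$ is the Liouville measure, and Lindenstrauss \cite{L} proved this for Hecke eigenfunctions on congruence surfaces. For a general surface Anantharaman \cite{A} showed that $\mu$ has positive entropy, and Anantharaman and Nonnenmacher \cite{AN} obtained the bound
$$
h_{\mathrm{KS}}(\mu)\geq\tfrac12 .
$$
As no invariant measure has entropy above $1$, at most half of the mass can sit on closed geodesics.

The value $1/2$ is a natural barrier. For quantum cat maps the average of the Lebesgue measure and a periodic orbit is a semiclassical measure \cite{FND}, and this example is extremal \cite{FN}. On a surface such a measure is compatible both with \cite{AN} and with the full support theorem of Dyatlov and Jin \cite{DJ}. To our knowledge it has not been ruled out (see the surveys \cite{D} and \cite{No}). We rule it out with an explicit margin. For $g\in X$ let $h(g)\in[0,1]$ be the entropy of the ergodic component of $\mu$ through $g$.

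\begin{theorem}\label{mthm}
Let $\mu$ be a semiclassical measure on a compact hyperbolic surface, and let $\beta$ be the weight of the Liouville measure in its ergodic decomposition. Then
\begin{align}\label{main}
\int_{\{h<1/5\}}(1-h)\,d\mu\leq\tfrac45\,\beta .
\end{align}
Consequently $\mu\{h=0\}\leq 4/9$. If moreover $\mu\{1/5\leq h<1\}=0$, then $h_{\mathrm{KS}}(\mu)\geq 5/9$.
\end{theorem}

The left hand side of \eqref{main} is also at most $1-\beta$, and hence at most $4/9$. This gives the last two assertions, since $h_{\mathrm{KS}}(\mu)=\int h\,d\mu$.

\begin{remark}
Dyatlov \cite{D} conjectures that every semiclassical measure has entropy greater than $1/2$ and has a Liouville component. We do not prove these conjectures in full. The theorem gives the first when $\mu\{1/5\leq h<1\}=0$, and the second when $\mu\{h<1/5\}>0$. Cohen and Dyatlov list in \cite{CD} a paper in preparation on the entropy of semiclassical measures, which we have not seen.
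\end{remark}

\begin{remark}
The analytic input is a large values estimate for twisted horocycle integrals (Lemma \ref{large}). For a single integral it corresponds to the exponent $5/6$ of Flaminio, Forni and Tanis \cite{FFT}. In general it has the strength of Jutila's sixth moment bound \cite{J} for modular $L$-functions. Its proof follows the pattern of \cite{J} and of Bombieri and Iwaniec \cite{BI}, namely a fourth moment combined with a spacing problem. The idea of playing a scar against equidistribution one Ehrenfest time later comes from \cite{FN}.
\end{remark}

\section{Preliminaries}

We write $e(x)=e^{2\pi ix}$ and
$$
a(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\bar n(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix}.
$$
Thus $n(x)a(t)=a(t)n(e^{-t}x)$ and $\bar n(y)a(t)=a(t)\bar n(e^ty)$. The geodesic flow is $g\mapsto ga(t)$, and the Liouville measure is the Haar probability measure $dg$. Distances on $X$ come from a left invariant Riemannian metric. Implied constants may depend on $\Gamma$.

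Let $u$ run through the eigenfunctions defining $\mu$, with eigenvalue $\frac14+r^2$. Set
$$
T=r/\pi,\qquad \tau=\log T .
$$
The symbol $o(1)$ refers to the limit along this sequence. The function $u$ generates a principal series representation $\rho$, which we realize on $L^2(\R)$ by
$$
\rho(g^{-1})f(z)=|cz+d|^{-1-2ir}f\left(\frac{az+b}{cz+d}\right),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
$$
So there is an isometry $f\mapsto\phi[f]$ into $L^2(X)$ with $\phi[f](gg')=\phi[\rho(g')f](g)$. An orthonormal basis of weight vectors is given by
$$
v_k(z)=\pi^{-\frac12}(1+z^2)^{-\frac12-ir}\zeta^k,\qquad \zeta=\frac{1+iz}{1-iz}.
$$
We put $\phi_k=\phi[v_k]$, with $\phi_0=u$. By the work of Zelditch \cite{Z} (see also \cite{SV}), for smooth $\mathrm{SO}(2)$-finite $F$ we have
\begin{align}\label{lift}
\sum_k\langle F\phi_k,\phi_0\rangle=\mu(F)+o(1).
\end{align}
Depending on conventions, $\mu$ has to be replaced here by its time reversal. This does not affect the theorem.

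Let $f_\alpha(z)=2^{1/4}\alpha^{-1/2}e^{-\pi z^2/\alpha^2}$, a unit vector with Fourier transform $f_{1/\alpha}$. We define probability measures
$$
\lambda_t=\bigl|\phi[f_{e^{-t}}](g)\bigr|^2dg .
$$
The image of $\lambda_t$ under $g\mapsto ga(v)$ is $\lambda_{t+v}$. The following is a variant of Wolpert's positive lift \cite{Wo}.

\begin{lemma}\label{limit}
Let $F$ be smooth and $\mathrm{SO}(2)$-finite. Uniformly for $0\leq t\leq\tau$ we have
$$
\lambda_t(F)=\mu(F)+O_F(e^{-t}+e^{t-\tau})+o(1).
$$
\end{lemma}

\begin{proof}
The raising and lowering operators are complex conjugate vector fields with $E^{\pm}\phi_k=(\frac12+ir\pm k)\phi_{k\pm1}$. Integrating $E^+(F\phi_k\bar\phi_{l+1})$ over $X$ gives
$$
(\tfrac12+ir+k)\langle F\phi_{k+1},\phi_{l+1}\rangle-(\tfrac12+ir+l)\langle F\phi_k,\phi_l\rangle\ll_F1 .
$$
These inner products vanish unless $k-l\ll_F1$. Hence
$$
\langle F\phi_{l+d},\phi_l\rangle=\langle F\phi_d,\phi_0\rangle+O_F(|l|/r).
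$$
Write $f_\alpha=\sum c_lv_l$ with $\alpha=e^{-t}$. Then $\sum_lc_{l+d}\bar c_l=\int\zeta^{-d}f_\alpha^2\,dz=1+O_d(\alpha)$. The operator $(1+z^2)\partial_z+(1+2ir)z$ multiplies $v_l$ by $2il$, and so $\sum l^2|c_l|^2\ll(\alpha^{-1}+r\alpha)^2$. It remains to expand $\lambda_t(F)$ and to apply Cauchy's inequality and \eqref{lift}.
\end{proof}

Next we replace $h$ by a continuous function which controls the number of orbits.

\begin{lemma}\label{cost}
For every $\varepsilon>0$ there is a Lipschitz function $c\geq0$ on $X$ with $\int|c-h|\,d\mu\leq\varepsilon$, which has the following property. For all $g\in X$ and $m,I\geq0$, the set
$$
\left\{x\in[0,1]:\int_0^mc\bigl(gn(x)a(-v)\bigr)dv\leq I\right\}
$$
is covered by $O_{c,\varepsilon}(e^{I+\varepsilon m})$ intervals of length $e^{-m}$. The same holds with $g\bar n(x)a(v)$ in place of $gn(x)a(-v)$.
\end{lemma}

\begin{proof}
The entropy of the time one map is upper semicontinuous \cite{Ne}. So $h_{\mathrm{KS}}(\mu)=\inf_f(P(f)-\mu(f))$, where $P$ is the pressure and $f$ is continuous \cite[Theorem 9.12]{Wa}. Take $c_0=P(f)-f$ with $\mu(c_0)\leq h_{\mathrm{KS}}(\mu)+\varepsilon/3$. By the variational principle, $\nu(c_0)\geq h_{\mathrm{KS}}(\nu)$ for every $a(1)$-invariant probability measure $\nu$. In particular the ergodic average of $c_0$ along the flow is at least $h$ almost everywhere, and so it is within $\varepsilon/3$ of $h$ in $L^1(\mu)$.

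Let $c$ be a close Lipschitz majorant of the positive part of $L^{-1}\int_0^Lc_0(ga(v))dv$, with $L$ large. Then $\int|c-h|\,d\mu\leq\varepsilon$, and still $\nu(c)\geq h_{\mathrm{KS}}(\nu)$ for all $\nu$. Hence $-\int_0^1c(ga(-v))dv$ has non-positive pressure for the map $a(-1)$.

As $\Gamma$ is cocompact, the distance from $g$ to $gn(x)$ is bounded below for $e^{-1}\leq|x|\leq1$. So an $e^{-m}$-separated set of $x\in[0,1]$ gives points $gn(x)$ whose orbits under $a(-1)$ separate by a fixed amount before time $m+1$. By the definition of pressure, the sum of $\exp(-\int_0^mc)$ over such a set is $O(e^{\varepsilon m})$. This gives the covering bound. The other case is symmetric.
\end{proof}

We shall use three more known results. By Burger \cite{Bu} there is $\theta_0>0$ such that, uniformly in $w\in X$ and $V\geq1$,
\begin{align}\label{burger}
\frac1V\int_0^VF(w\bar n(v))\,dv=\int_XF\,dg+O\bigl(V^{-\theta_0}\|F\|_{C^3}\bigr).
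\end{align}
By comparing areas one sees that, uniformly in $g$ and $C\geq1$,
\begin{align}\label{count}
\#\{\gamma\in g^{-1}\Gamma g:\|\gamma\|\leq C\}\ll C^2 .
\end{align}
Finally let $b(p,z,Y)$ be smooth and compactly supported. Let $\varphi(p,z,Y)$ be real and smooth, with $\partial(\varphi_Y,\varphi_{YY})/\partial(p,z)\neq0$ on the support of $b$. H\"ormander \cite{Ho} proved that $\int e(\lambda\varphi)\,b\,H(Y)\,dY$ has norm $O_q(\lambda^{-2/q}\|H\|_\infty)$ in $L^q(\R^2)$ for every $q>4$. Hence for $\lambda\geq1$ and $\kappa>0$ we have
\begin{align}\label{horm}
\iint\left|\int e(\lambda\varphi)\,b\,H(Y)\,dY\right|^4dp\,dz\ll_\kappa\lambda^{-2+\kappa}\|H\|_\infty^4 .
\end{align}

\section{The intertwining operator and the uncertainty principle - I}

Set $\varphi_x(s)=-T\log|1-xs/T|$ and
$$
\B\psi(s)=(\tanh\pi r)^{\frac12}\int_\R\mathcal K(x,s)\psi(x)\,dx,\qquad \mathcal K(x,s)=\frac{e(\varphi_x(s))}{|1-xs/T|}.
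$$
After the substitution $s\mapsto T/s$ the integral is the convolution with the distribution $|x|^{-1-2ir}$. The Fourier transform of this distribution has constant modulus $(T\tanh\pi r)^{-1/2}$. So $\B$ is unitary on $L^2(\R)$. We let it act on $L^2(X\times\R)$ in the second variable. For $\alpha,\delta>0$ consider the unit vectors
$$
\Psi(g,x)=f_\alpha(x)\,\phi[f_\delta](gn(x)),\qquad
\Psi'(g,s)=f_{1/\delta}(s)\,\phi[f_\alpha](g\bar n(s/T)).
$$
Under the density $|\Psi|^2$ the point $gn(x)$ has law $\lambda_{-\log\delta}$. Under $|\Psi'|^2$ the point $g\bar n(s/T)$ has law $\lambda_{-\log\alpha}$.

\begin{lemma}\label{transfer}
If $\delta/\alpha\to0$ and $\alpha/(T\delta)\to0$, then $\|\B\Psi-\Psi'\|=o(1)$.
\end{lemma}

\begin{proof}
We need to show that $\langle\B\Psi,\Psi'\rangle\to1$. Restrict $\Psi$ to $|x|\leq C\alpha$ and $\Psi'$ to $|s|\leq C/\delta$. The resulting error is uniformly small when the constant $C$ is large. Integrating over $g$, we are left with
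$$
\iint f_\alpha(x)f_{1/\delta}(s)\left[\int f_\delta(z-x)\,\mathcal K(x,s)\overline{\mathcal K(z,s)}\,f_\alpha(z')\,dz\right]dx\,ds,
$$
where $z'=z/(1-zs/T)$. Put $z=x+\delta v$. For bounded $v$ we have
$$
\mathcal K(x,s)\overline{\mathcal K(z,s)}=e(-s\delta v)+o(1),\qquad f_\alpha(z')=f_\alpha(x)+o(\alpha^{-\frac12}).
$$
For all $v$ we have $|\mathcal K(z,s)|f_\alpha(z')=|1+z's/T|f_\alpha(z')\ll\alpha^{-1/2}$. By dominated convergence the bracket equals $f_\alpha(x)f_{1/\delta}(s)+o(\sqrt{\delta/\alpha})$, and the lemma follows.
\end{proof}

By Lemma \ref{limit} the orbit of a $\lambda_0$-random point is distributed like $\mu$ between the times $0$ and $\tau$. We will now join such orbits into a longer path. For the rest of the paper fix
$$
0<\eta<\tfrac1{100},\qquad \varepsilon=\eta^2,\qquad K=\lceil1/\varepsilon\rceil,\qquad \ell=\tau/K,
$$
and let $c$ be given by Lemma \ref{cost}.

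\begin{lemma}\label{path}
There is a random path $\x:[0,K\tau]\to X$ such that each $\x(t)$ has law $\lambda_{t'}$ for some $t'\in[\tau-2\ell,\tau-\ell]$, and such that the following holds with probability $1-o(1)$. We have
\begin{align}\label{shadow}
\mathrm{dist}\bigl(\x(t)a(-v),\x(t-v)\bigr)\leq e^{-\ell/2}\qquad\text{for }0\leq v\leq\min\{t,\tau-3\ell\},
\end{align}
and the integrals $C_i=\int_{i\ell}^{(i+1)\ell}c(\x(t))dt$ satisfy
\begin{align}\label{pairs}
C_i+C_{i+K}\geq(1-4\varepsilon)\ell\qquad\text{for }0\leq i<K^2-K.
\end{align}
\end{lemma}

\begin{proof}
Take $\alpha=1$ and $\delta=e^{-\ell}$. Choose $g$ with density $\|\Psi(g,\cdot)\|^2$, and let $\psi$ be the unit vector proportional to $\Psi(g,\cdot)$. Let $x$ have density $|\psi|^2$ and let $s$ have density $|\B\psi|^2$. Put
$$
Z=\int_0^\ell c\bigl(gn(x)a(-v)\bigr)dv,\qquad Z'=\int_{\tau-\ell}^{\tau}c\bigl(g\bar n(s/T)a(v)\bigr)dv,
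$$
except that $Z=\infty$ if $|x|>\tau$ and $Z'=\infty$ if $|s|>\tau e^\ell$. By Lemma \ref{cost} the sets $\{Z\leq I\}$ and $\{Z'\leq I'\}$ have Lebesgue measure $O(\tau e^{I+\varepsilon\ell-\ell})$ and $O(\tau e^{I'+\varepsilon\ell})$. Suppose that $I+I'=(1-3\varepsilon)\ell$. Then the restriction of $\B$ to these sets has Hilbert--Schmidt norm at most $\iota=e^{-\varepsilon\ell/3}$. Conditionally on $g$ this gives
$$
\mathbb P(Z\leq I)+\mathbb P(Z'\leq I')\leq1+\iota .
$$
Let $q$ be uniform in $[0,1]$. Couple $x$ and $s$ so that $Z$ is at its $q$-quantile and $Z'$ is at its $q'$-quantile, where $q'\equiv1+2\iota-q\bmod1$. Whenever $q>2\iota$, the last inequality with $I=Z$ forces $Z+Z'>(1-3\varepsilon)\ell$.

Set $\mathbf g=gn(x)a(-\ell)$ and $\mathbf g'=g\bar n(s/T)$. The first point has law $\lambda_0$. By Lemma \ref{transfer} so does the second, after a change on an event of probability $o(1)$. Comparing both with $ga(t)$, we have with probability $1-o(1)$
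\begin{align}\label{close}
\mathrm{dist}\bigl(\mathbf ga(\ell+t),\mathbf g'a(t)\bigr)\ll\tau(e^{-t}+e^{t+\ell-\tau})\qquad\text{for all }t .
\end{align}
Now take a Markov chain $\mathbf g_i$, $-K\leq i\leq K^2$, in which each pair $(\mathbf g_i,\mathbf g_{i+1})$ is distributed like $(\mathbf g,\mathbf g')$. Define $\x(t)=\mathbf g_ia(t-i\ell)$, with $i$ determined by $\tau-2\ell\leq t-i\ell<\tau-\ell$.

By \eqref{close} all the points $\mathbf g_ia(t-i\ell)$ with $\ell\leq t-i\ell\leq\tau-\ell$ are within $O(K\tau e^{-\ell})$ of $\x(t)$. This gives \eqref{shadow}. Again by \eqref{close}, the integrals $C_i$ and $C_{i+K}$ differ by $O(\log\tau)$ from the variables $Z$ and $Z'$ of the pair $(\mathbf g_i,\mathbf g_{i+1})$. This gives \eqref{pairs}.
\end{proof}

\section{The integral $\mathcal H(j,\nu)$ and the spacing problem}\label{spacing}

This section and the next do not involve the eigenfunction. For $w\in X$ write $F_w(s)=F(w\bar n(s))$. Let $\|F\|_{C^3}\leq1$, let $N$ be large, and let $1\leq Q\leq N^{1/2}$. Set
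$$
U=(QN)^{\frac13},\qquad S=N/U,\qquad \Delta=N^\kappa,
$$
with $0<\kappa<\frac1{100}$. Then $U\leq S$ and $QS=U^2$. We write $P\lesssim P'$ for $P\ll\Delta^{O(1)}P'$, where the exponent is absolute.

We first show that the pieces of $F_w$ of length $U$ are close to reparametrizations of a few fixed functions. Choose $O(\Delta^6)$ points $g_p$ which are $\Delta^{-2}$-dense in $X$. With $w_1=wa(-\log U)$, we can write for each $j\in\Z$
\begin{align}\label{net}
w_1\bar n(j)=g_{p(j)}\,n(z_j)a(u_j)\bar n(y_j),\qquad z_j,u_j,y_j\ll\Delta^{-2}.
\end{align}
For $|y|\leq1$ define $Y=Y_j(y)$ by
$$
y+y_j=\frac{e^{u_j}Y}{1-z_jY}.
$$
Multiplying the matrices we find that
$$
w\bar n(U(j+y))=g_{p(j)}\,\bar n(Y)\,a(\log U)\,a(u')\,n(z'/U)
$$
with $u',z'\ll\Delta^{-2}$. Put $H_p(Y)=F(g_p\bar n(Y)a(\log U))$. Let $\chi$ be real, smooth and supported in $[-1,1]$, with $\sum_j\chi(y-j)^2=1$. Then
\begin{align}\label{tilde}
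\tilde F(s):=\sum_j\chi\left(\frac sU-j\right)^2H_{p(j)}\left(Y_j\left(\frac sU-j\right)\right)=F_w(s)+O(\Delta^{-2}).
\end{align}
For $\nu\in\frac12\Z$ we set
$$
\mathcal H(j,\nu)=\int\chi(y)H_{p(j)}(Y_j(y))\,e(\nu y)\,dy .
$$

Now suppose that we are given $O(Q)$ functions $e_l(s)=b_l(s)e(\vartheta_l(s))$, supported in a common interval $W$ of length $O(N)$. Write $\xi_l=\vartheta_l'$. We assume that within distance $2U$ of $W$
\begin{align}\label{test}
\Delta^{-1}\ll|\xi_l|\ll1,\qquad b_l^{(k)},\ \xi_l^{(k)}\ll N^{-k}\quad\text{for }0\leq k\leq k_0=\lceil3/\kappa\rceil .
\end{align}
Let $\Omega$ be the set of pairs $(j,\nu)$ such that $Uj$ is within $U$ of $W$, and $|\nu-U\xi_l(Uj)|\leq\Delta$ for some $l$. Note that $|\Omega|\lesssim QS=U^2$.

\begin{lemma}\label{omega}
We have
$$
\sum_{(j,\nu)\in\Omega}|\mathcal H(j,\nu)|^2\lesssim U .
$$
\end{lemma}

\begin{proof}
After a shift of $j$ we may assume that $j\ll S$ on $\Omega$. To $(j,\nu)$ attach the triple $(p,\omega,z)=(p(j),\nu e^{u_j},z_j)$. Here $U/\Delta\ll|\omega|\ll U$. For each $p$ divide the $(\omega,z)$-plane into cells of size $1\times U^{-1}$.

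We change the variable from $y$ to $Y$ and apply Fourier inversion to the smooth weight. With a fixed smooth cutoff $\chi_0$ supported in $[-3,3]$, this gives
$$
\mathcal H(j,\nu)\ll\int_\R\frac{|\mathcal H_{p,v}(\omega,z)|}{1+v^2}\,dv,
$$
where
$$
\mathcal H_{p,v}(\omega,z)=\int\chi_0(Y)H_p(Y)e(vY)\,e\left(\frac{\omega Y}{1-zY}\right)dY .
$$
The supremum of $|\mathcal H_{p,v}|^4$ on a cell is bounded in terms of the averages over the cell of $|\partial_\omega^{i}(U^{-1}\partial_z)^{k}\mathcal H_{p,v}|^4$, with $i,k\leq1$. These derivatives are integrals of the same type. The phase $\varphi$ satisfies H\"ormander's condition, because $\varphi_Y$ is proportional to $\omega$ and $\varphi_{YY}/\varphi_Y=2z/(1-zY)$. Applying \eqref{horm} on dyadic ranges of $\omega$, and then Minkowski's inequality, we get
$$
\sum_{\text{cells}}\ \max_{(j,\nu)\text{ in the cell}}|\mathcal H(j,\nu)|^4\lesssim1 .
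$$
By Cauchy's inequality it now suffices to show that the number of pairs $(j,\nu),(j',\nu')\in\Omega$ lying in a common cell is $\lesssim U^2$.

Take such a pair, and lift $w_1$ and $\Gamma$ to $\mathrm{SL}_2(\R)$. Put
$$
J=j-y_j,\quad J'=j'-y_{j'},\quad \mathsf a=e^{(u_{j'}-u_j)/2},\quad \mathsf b=(z_{j'}-z_j)e^{-(u_j+u_{j'})/2}.
$$
Then $\mathsf a\asymp1$, $\mathsf b\ll U^{-1}$ and $\nu=\mathsf a^2\nu'+O(1)$. Eliminating $g_p$ from \eqref{net} shows that the matrix
$$
\gamma=\bar n(J)\begin{pmatrix}\mathsf a&\mathsf b\\0&\mathsf a^{-1}\end{pmatrix}\bar n(-J')
=\begin{pmatrix}\mathsf a-\mathsf bJ'&\mathsf b\\ \mathsf aJ-\mathsf a^{-1}J'-\mathsf bJJ'&\mathsf a^{-1}+\mathsf bJ\end{pmatrix}
$$
belongs to $w_1^{-1}\Gamma w_1$. After conjugation by $a(\log S)$ its entries are $O(1+S|\mathsf b|)$. So by \eqref{count}, for $C\geq1$ there are $O(C^2)$ possible matrices $\gamma$ with $S|\mathsf b|\leq C$.

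Given $\gamma$ and $(j,\nu)$ there are $O(1)$ choices for $(j',\nu')$, as $\bar n(-j)\gamma\bar n(j')$ is bounded. Hence the matrices with $S|\mathsf b|\leq\Delta^2$ account for $\lesssim|\Omega|\lesssim U^2$ pairs.

Next fix $\gamma$ with $S|\mathsf b|\asymp C$, where $\Delta^2\leq C\ll S/U$. Also fix the indices $l,l'$ which put the two points in $\Omega$. Then
\begin{align}\label{reson}
\xi_l(Uj)=\mathsf a^2\xi_{l'}(Uj')+O(\Delta/U).
\end{align}
Consider two solutions whose values of $J$ differ by $d\geq0$. From the diagonal entries of $\gamma$ we see that their values of $\mathsf a$ differ by $\asymp dC/S$, and their values of $J'$ by $\asymp d$. By \eqref{test} the values of $\xi_l$ and $\xi_{l'}$ change by $O((d+1)/S)$. So \eqref{reson} yields
$$
\frac{dC}{\Delta S}\ll\frac{d+1}{S}+\frac\Delta U .
$$
Since $C\geq\Delta^2$ and $U\leq S$, it follows that $d\lesssim S/(CU)$. Thus there are $\lesssim S/(CU)$ choices for $j$, and then $\lesssim1$ for $j',\nu,\nu'$. Summing over $\gamma$, $l$, $l'$ and dyadic $C$, we get
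$$
\lesssim Q^2\sum_CC^2\frac S{CU}\ll\frac{Q^2S^2}{U^2}=U^2
$$
pairs, as required.
\end{proof}

\begin{lemma}\label{large}
Suppose in addition that $\sum_{l'}|\langle e_l,e_{l'}\rangle|\lesssim N$ for every $l$. Then
$$
\sum_l\left|\int\tilde F(s)e_l(s)\,ds\right|^2\lesssim N^{\frac53}Q^{\frac23}.
$$
\end{lemma}

\begin{proof}
By duality it suffices to bound $|\int\tilde F\Phi|^2$ for $\Phi=\sum d_le_l$ with $\sum|d_l|^2=1$. The hypothesis gives $\|\Phi\|^2\lesssim N$. Put
$$
\Phi(j,\nu)=\int\chi(y)\Phi(U(j+y))\,e(-\nu y)\,dy .
$$
By Parseval's identity on $[-1,1]$ we have
$$
\int\tilde F\Phi=\frac U2\sum_{j,\nu}\mathcal H(j,\nu)\Phi(j,\nu),\qquad \sum_{j,\nu}|\Phi(j,\nu)|^2=\frac2U\|\Phi\|^2 .
$$
As $U^2\leq N$, integration by parts gives $\Phi(j,\nu)\ll\sum_l(1+|\nu-U\xi_l(Uj)|)^{-k_0}$. So the terms outside $\Omega$ contribute $O(1)$. On $\Omega$ we use Cauchy's inequality and Lemma \ref{omega}, and we obtain $|\int\tilde F\Phi|^2\lesssim NU^2$.
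\end{proof}

\section{Thin sets and separation of scales}

Let $R\geq1$ and $2\leq N\leq T$. Given a set $E\subset[-R,R]$, list the points $x_i\in N^{-1}\Z$ for which $[x_i,x_i+N^{-1})$ meets $E$. We call $E$ \emph{$(N,\eta)$-thin} if there are $A,B\geq1$ with
$$
A^4B^5\leq N^{1-\eta},\qquad\text{and either } A=1\text{ or }N=T,
$$
such that every interval of length $1/A$ contains at most $B$ of the $x_i$.

Let $\varpi(s)=\varpi_0(Rs/T)$, where $0\leq\varpi_0\leq1$ is smooth, supported in $[-\frac1{10},\frac1{10}]$, and equal to $1$ near $0$. In this section implied constants may depend on $R$ and $\eta$. We also allow $T=\infty$. In that case $\varphi_x(s)=xs$, $\varpi=1$, and $\B$ is the inverse Fourier transform.

\begin{lemma}\label{single}
There is $\theta\in(0,1]$, depending only on $\eta$ and $\Gamma$, with the following property. Let $F$ be real with mean zero, and let $\psi,\psi'$ be supported in a common $(N,\eta)$-thin set. Then uniformly in $w$
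$$
\int\varpi\,F_w\,\B\psi\,\overline{\B\psi'}\,ds\ll N^{-\theta}\|F\|_{C^3}\|\psi\|\|\psi'\| .
$$
\end{lemma}

\begin{proof}
We may assume that the three norms equal $1$ and that $N$ is large. Suppose first that a function $\psi_0$ is supported within $O(1/V)$ of a point $x_0$, where $1\leq V\leq T$. Write $\B\psi_0=b\,e(\varphi_{x_0})$. We claim that
\begin{align}\label{slow}
\|b^{(k)}\|_{L^2(|s|\leq T/4R)}\ll_kV^{-k}\|\psi_0\| .
\end{align}
Indeed we have
\begin{align}\label{deriv}
\varphi_x'(s)-\varphi_{x_0}'(s)=\frac{x-x_0}{(1-xs/T)(1-x_0s/T)} .
\end{align}
So applying $(V\partial_s)^k$ to $b$ inserts in the integral a polynomial in the bounded quantities $V(x-x_0)$, $V/T$, $x$, $x_0$, $(1-x_0s/T)^{-1}$ and $(1-xs/T)^{-1}$. We separate the variables by expanding in powers of $xs/T$. Then \eqref{slow} follows from the unitarity of $\B$.

Let $\Delta=N^\kappa$. Group the points $x_i$ into consecutive intervals $J$ of length $\Delta^{-1}$, and split $\psi=\sum\psi_J$ and $\psi'=\sum\psi'_J$ accordingly. Suppose that $J$ and $J'$ are equal or adjacent. By \eqref{slow} the function $G=\varpi\,\B\psi_J\,\overline{\B\psi'_{J'}}$ satisfies
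$$
\|G\|_1+\Delta\|G'\|_1\ll\|\psi_J\|\|\psi'_{J'}\| .
$$
We replace $F_w$ by its moving average of length $\Delta^{1/2}$ and apply \eqref{burger}. These pairs then contribute $O(\Delta^{-1/2}+\Delta^{-\theta_0/2})$ in total.

For the other pairs we replace $F_w$ by the function $\tilde F$ of \eqref{tilde}, formed with $Q=A^2B\leq N^{1/2}$. The total error is $O(\Delta^{-1})$. Fix such a pair $J,J'$. Let $\psi_i$ be the restriction of $\psi$ to $[x_i,x_i+N^{-1})$, and write $\B\psi_i=b_i\,e(\varphi_{x_i})$. Split $\varpi$ smoothly into pieces supported on intervals $W$ of length $N/100R$, with bounded overlap. By \eqref{slow} and Sobolev's inequality, the numbers
$$
m_{i,W}=\max_{k\leq k_0}N^k\sup_W|b_i^{(k)}|
$$
satisfy $\sum_Wm_{i,W}^2\ll N^{-1}\|\psi_i\|^2$. Define $m'_{i,W}$ from $\psi'$ in the same way. The contribution of $W$ has the shape
$$
\sum_{i\in J}\sum_{i'\in J'}m_{i,W}\,m'_{i',W}\,M(i,i'),\qquad M(i,i')=\int\tilde F(s)e_{i,i'}(s)\,ds .
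$$
Here $e_{i,i'}$ has phase $\varphi_{x_i}-\varphi_{x_{i'}}$, and it satisfies \eqref{test} by \eqref{deriv}. It therefore suffices to show that the matrix $M$ has norm $\lesssim N^{1-\eta/6}$, and to take $\kappa$ to be a small multiple of $\eta$.

Split the points of $J$, and also those of $J'$, into $O(B)$ classes which are $A^{-1}$-separated. When $A=1$ we take the classes to be singletons. For a class $\mathcal C\subset J$, the set $\mathcal C\times J'$ has $O(Q)$ elements. We check the hypothesis of Lemma \ref{large} for this family. The derivatives of all the phases below are rational functions of bounded degree. So van der Corput's tests apply after splitting $W$ into $O(1)$ intervals.

By \eqref{deriv} and the first derivative test, $\sum_{l'}|\langle e_{i,i'},e_{i,l'}\rangle|\ll N\log N$. Now let $l\in\mathcal C$ with $l\neq i$, so that $N=T$. With $y=s/T$, the phase of $e_{i,i'}\bar e_{l,l'}$ has $s$-derivative
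$$
\Theta(y)=(x_i-x_l)p_1(y)-(x_{i'}-x_{l'})p_2(y).
$$
Here $p_1=(1-x_iy)^{-1}(1-x_ly)^{-1}$, and $p_2$ is formed likewise from $x_{i'},x_{l'}$. The function $x/(1-xy)$ has derivative $\asymp1$ in $x$, and $J,J'$ are at least $\Delta^{-1}$ apart. Hence $|p_1'/p_1-p_2'/p_2|\gg\Delta^{-1}$. Solving for $x_i-x_l$ we find that
$$
|\Theta(y)|+|\Theta'(y)|\gg\Delta^{-1}|x_i-x_l| .
$$
The first and second derivative tests now give $\langle e_{i,i'},e_{l,l'}\rangle\lesssim T^{1/2}|x_i-x_l|^{-1/2}$. The sum of this over $l$ and $l'$ is $\lesssim T^{1/2}A^2B\leq N$.

So Lemma \ref{large} applies. By Cauchy's inequality the blocks of $M$ satisfy
$$
\sum_{\mathcal C'\subset J'}\|M_{\mathcal C,\mathcal C'}\|\lesssim B^{\frac12}N^{\frac56}Q^{\frac13}=N^{\frac56}(A^4B^5)^{\frac16}\leq N^{1-\frac\eta6}.
$$
The same holds with $J$ and $J'$ interchanged, and Schur's test completes the proof.
\end{proof}

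We will also need a union of thin sets over an unbounded number of scales.

\begin{lemma}\label{multi}
There is $A_0\geq2$, depending only on $\eta$ and $\Gamma$, with the following property. Let $F\geq0$ be smooth, let $\varepsilon'>0$, and let $N_1$ be large in terms of $F,R,\eta,\varepsilon'$. Let $N_1<N_2<\dots\leq T^{1/4}$ be finitely many numbers with $N_{k+1}\geq N_k^{A_0}$. If $E_k$ is $(N_k,\eta)$-thin and $\psi$ is supported in $\bigcup E_k$, then for every $w$
$$
\int\varpi\,F_w\,|\B\psi|^2ds\leq\left(\int_XF\,dg+\varepsilon'\right)\|\psi\|^2 .
$$
\end{lemma}

\begin{proof}
Let $\theta$ be given by Lemma \ref{single} for $\eta/2$, and take $A_0=20/\theta$. We first treat $T=\infty$. Here we assume only that $E_k\subset[-3R,3R]$ is covered by $O(N_k^{(1-\eta)/5})$ intervals of length $1/N_k$. Such a set is $(N_k,\eta/2)$-thin, with a larger $R$.

Let $P_k$ be the projection onto the functions with spectrum in $\bigcup_{k'\geq k}E_{k'}$. We show by downward induction that
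\begin{align}\label{induct}
\|P_kG_wP_k\|\leq N_k^{-\theta/2}\|G\|_{C^3}
\end{align}
for all $w$ and all real $G$ of mean zero. For the last index this is Lemma \ref{single}. For the inductive step let $\|G\|_{C^3}=1$, and write $N=N_k$, $P=P_{k+1}$ and $P'=P_k-P$. Both $P'G_wP'$ and $PG_wP$ have norm $O(N^{-\theta})$. So we only need the same bound for $P'G_wP$.

Let $0\leq q\leq1$ be equal to $1$ on $E_k$ and supported within $1/N$ of it, with $q^{(i)}\ll N^i$. Let $\mathcal Q$ be the corresponding Fourier multiplier, so that $P'\leq\mathcal Q$. Writing $\mathcal T_v$ for translation by $v$, we have
$$
G_w\mathcal QG_w=\int\hat q(v)\,G^v_w\,\mathcal T_v\,dv,\qquad G^v(g)=G(g)G(g\bar n(v)).
$$
Here $\|G^v\|_{C^3}\ll(1+|v|)^6$ and $\int|\hat q(v)|(1+|v|)^6dv\ll N^7$. The translations commute with $P$. So applying the inductive hypothesis to $G^v$ minus its mean, we get
$$
PG_w\mathcal QG_wP=P\mathcal MP+O(N^7N_{k+1}^{-\theta/2}),\qquad \mathcal M=\int_XG_{w'}\mathcal QG_{w'}\,dw' .
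$$
The error is $O(N^{-3})$, and $\mathcal M$ is a Fourier multiplier. Let $I\subset[-3R,3R]$ be any interval of length $1/N$. Lemma \ref{single} for the set $I\cup\operatorname{supp}q$ shows that $\mathcal M$ has norm $O(N^{-2\theta})$ on the functions with spectrum in $I$. Hence $\|P\mathcal MP\|\ll N^{-2\theta}$ and $\|P'G_wP\|\ll N^{-\theta}$. This proves \eqref{induct}, as $N_1$ is large. Taking $G=F-\int F$ settles the case $T=\infty$.

For finite $T$ choose a smooth partition $\sum\chi_W^2=1$, adapted to intervals $W$ of length $T^{1/3}$. Suppose that $W$ meets the support of $\varpi$ at $s_0$. On $W$ we have
$$
\varphi_x'(s)=\frac{x}{1-xs_0/T}+O(T^{-\frac23}).
$$
Let $E_k'$ be the $T^{-1/4}$-neighbourhood of the image of $E_k$ under $x\mapsto x/(1-xs_0/T)$. By repeated integration by parts, $\chi_W\B\psi$ has spectrum in $\bigcup E_k'$, up to an error of norm $O(T^{-2}\|\psi\|)$. The sets $E_k'$ satisfy the assumption made above. We apply the case $T=\infty$ to each $\chi_W\B\psi$ and sum over $W$, using $\varpi\leq1$ and the unitarity of $\B$.
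\end{proof}

\section{The intertwining operator and the uncertainty principle - II}

We now return to the eigenfunction. For $D\geq1$ let $m_k=D(1+\eta)^k$, where $k\geq0$ and $m_k\leq\tau-3\ell$. Let $\mathcal E\subset X$ be the union of the sets
\begin{align}\label{E1}
\left\{g:\int_0^{m_k}c(ga(-v))\,dv\leq\left(\frac15-\frac\eta2\right)m_k\right\}
\end{align}
and the sets
\begin{align}\label{E2}
\left\{g:5\int_{i\ell}^{\tau-3\ell}c(ga(-v))\,dv+4i\ell\leq(1-\eta)\tau\right\},\qquad 0\leq i\leq K/2 .
\end{align}
From here on the constant in $O(\eta)$ is absolute.

\begin{lemma}\label{upper}
If $D$ is sufficiently large, then uniformly for $\tau-2\ell\leq t\leq\tau-\ell$ we have
$$
\lambda_t(\mathcal E)\leq\beta+O(\eta)+o(1).
$$
\end{lemma}

\begin{proof}
For $g\in X$ consider the set $E(g)=\{|x|\leq R:gn(x)\in\mathcal E\}$. Put $N_k=e^{m_k}$. By Lemma \ref{cost} the part of $E(g)$ coming from \eqref{E1} is $(N_k,\eta/2)$-thin when $D$ is large, with $A=1$ and $B\ll N_k^{1/5-\eta/2+\varepsilon}$.

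For \eqref{E2} take $A=e^{i\ell}$, and apply Lemma \ref{cost} on each interval of length $1/A$. Passing from intervals of length $e^{3\ell-\tau}$ to length $1/T$ costs a factor $O(T^{3\varepsilon})$. So we can take $B\ll(T^{1-\eta}A^{-4})^{1/5}T^{4\varepsilon}$, and this part is $(T,\eta/2)$-thin.

We split the indices with $N_k\leq T^{1/4}$ into residue classes, so that Lemma \ref{multi} (for $\eta/2$) applies to each class. There are $O(1/\eta)$ other indices $k$, and at most $K$ indices $i$. Thus $E(g)$ is a disjoint union of at most $J_0$ sets, to each of which Lemma \ref{single} or Lemma \ref{multi} applies. The number $J_0$ depends only on $\eta$ and $\Gamma$.

The remaining parameters are chosen in the following order. Since the Liouville measure is ergodic, $\mu-\beta\,dg$ is singular with respect to it. So there is a smooth $\mathrm{SO}(2)$-finite function $0\leq F\leq1$ with
$$
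\int_XF\,dg\leq\eta^2/J_0,\qquad \mu(F)\geq1-\beta-\eta .
$$
By Lemma \ref{limit} there is a constant $\alpha\geq1$ with $\lambda_{\tau-\log\alpha}(F)\geq\mu(F)-\eta+o(1)$. Next we choose $R$ with $\int_{|x|>R}f_\alpha^2\leq\eta$. Finally we take $D$ so large that Lemma \ref{multi} holds with $\varepsilon'=\eta^2/J_0$. For large $T$ the triangle inequality then gives
\begin{align}\label{orth}
\int\varpi\,F_w\,|\B\psi|^2ds\leq2\eta^2\|\psi\|^2
\end{align}
for all $g$ and $w$, and all $\psi$ supported in $E(g)$.

We use Lemma \ref{transfer} with this $\alpha$ and with $\delta=e^{-t}$. Let $P$ be multiplication by the indicator function of $\{(g,x):x\in E(g)\}$. Then $\|P\Psi\|^2\geq\lambda_t(\mathcal E)-\eta$. Let $P'$ be multiplication by the square root of
$$
\varpi(s)F\bigl(g\bar n(s/T)a(\tau)\bigr)=\varpi(s)F_{ga(\tau)}(s).
$$
As $e^t=o(T)$, we have
$$
\|P'\Psi'\|^2=\lambda_{\tau-\log\alpha}(F)+o(1)\geq1-\beta-2\eta+o(1).
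$$
On the other hand \eqref{orth} gives $\|P'\B P\|\leq2\eta$. Therefore
$$
\|P'\Psi'\|\leq\|(1-P)\Psi\|+2\eta+o(1)\leq\bigl(1-\lambda_t(\mathcal E)+\eta\bigr)^{\frac12}+2\eta+o(1).
$$
Squaring this and comparing with the lower bound, we get the lemma.
\end{proof}

\section{The rising sun argument}

It remains to show that the path $\x$ of Lemma \ref{path} spends much of its time in $\mathcal E$. For this we use F. Riesz's rising sun argument. We work on the event where \eqref{shadow} and \eqref{pairs} hold. Write $c_t=c(\x(t))$ and $\sigma=\frac15-\eta$, and let $D$ be as in Lemma \ref{upper}. For $0\leq t\leq K\tau$ define
$$
\Lambda(t)=\max_{0\leq m\leq t}\int_{t-m}^t(\sigma-c_v)\,dv,\qquad \mathcal S=\{t:\Lambda(t)>D\}.
$$

\begin{lemma}\label{sun}
Let $T$ be large and let $t\in\mathcal S$. Then $\Lambda(t)\leq\tau$ and $\x(t)\in\mathcal E$.
\end{lemma}

\begin{proof}
Let $m$ attain the maximum. Then $m>D$ and
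\begin{align}\label{witness}
\int_{t-m}^tc_v\,dv<\sigma m-D .
\end{align}
By \eqref{shadow} we may replace $c_{t-v}$ by $c(\x(t)a(-v))$ in any integral over a part of $0\leq v\leq\min\{m,\tau-3\ell\}$, with error $o(1)$.

If $m\leq\tau-3\ell$, choose $k$ with $m_k\leq m<(1+\eta)m_k$. As $c\geq0$, the point $\x(t)$ lies in \eqref{E1}. If $\tau-3\ell<m\leq\tau$, it lies in \eqref{E2} with $i=0$.

Now let $m>\tau$. The interval $[t-m,t]$ contains at least $m/\ell-2$ consecutive blocks $[i\ell,(i+1)\ell]$. Among them are at least $\frac12(m/\ell-2-K)$ disjoint pairs of the form $(i,i+K)$. So by \eqref{pairs} the left hand side of \eqref{witness} is at least $\frac12(1-4\varepsilon)(m-\tau-2\ell)$. This forces $m<2\tau$. In particular $\Lambda(t)\leq\sigma m\leq\tau$ in all cases.

Write $m=\tau+u$. The intervals $[t-m,t-\tau]$ and $[t-u,t]$ are translates of each other by $\tau$. By \eqref{pairs} they contribute at least $(1-4\varepsilon)(u-2\ell)\geq u-6\varepsilon\tau$ to \eqref{witness}. Hence
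$$
5\int_u^\tau c_{t-v}\,dv+4u\leq(1-5\eta+30\varepsilon)\tau .
$$
So $u\leq\tau/4$, and $\x(t)$ lies in \eqref{E2} with $i=\lceil u/\ell\rceil$.
\end{proof}

Lemmas \ref{path}, \ref{upper} and \ref{sun} give
\begin{align}\label{S-upper}
\frac{\mathbb E|\mathcal S|}{K\tau}\leq\beta+O(\eta)+o(1).
\end{align}
For a lower bound observe that $\Lambda(0)=0$, and that $\Lambda'(t)=\sigma-c_t$ almost everywhere on $\mathcal S$. Hence $\int_{\mathcal S}(\sigma-c_t)dt=(\Lambda(K\tau)-D)_+\leq\tau$. This can be rewritten as
\begin{align}\label{S-lower}
(1-\sigma)|\mathcal S|\geq\int_{\mathcal S}(1-c_t)\,dt-\tau .
\end{align}

The backward ergodic average of $c$ is within $\varepsilon=\eta^2$ of $h$ in $L^1(\mu)$. So it is less than $\sigma$ on $\{h\leq\frac15-2\eta\}$, outside a set of measure at most $\eta$. Therefore, for a large constant $L$, the open set
$$
\mathcal O=\left\{g:\int_0^L\bigl(\sigma-c(ga(-v))\bigr)dv>D+1\right\}
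$$
contains $\{h\leq\frac15-2\eta\}$ up to a set of $\mu$-measure at most $2\eta$. If $t\geq L$ and $\x(t)\in\mathcal O$, then $t\in\mathcal S$ by \eqref{shadow}. It follows that
$$
\int_{\mathcal S}(1-c_t)\,dt\geq\int_0^{K\tau}G(\x(t))\,dt-L,\qquad G=\mathbf 1_{\mathcal O}\,(1-c)_+-(c-1)_+ .
$$
The function $G$ is bounded and lower semicontinuous. By Lemma \ref{limit} the law of $\x(t)$ tends weakly to $\mu$, uniformly in $t$. Since $\int|c-h|\,d\mu\leq\varepsilon$ and $h\leq1$, we get
$$
\mathbb E\,G(\x(t))\geq\mu(G)+o(1)\geq\int_{\{h\leq1/5-2\eta\}}(1-h)\,d\mu-O(\eta)+o(1).
$$
We take expectations in \eqref{S-lower}, divide by $K\tau$, and insert \eqref{S-upper}. Letting $T\to\infty$ we arrive at
$$
\int_{\{h\leq1/5-2\eta\}}(1-h)\,d\mu\leq\tfrac45\,\beta+O(\eta).
$$
As $\eta\to0$ this gives \eqref{main}, and Theorem \ref{mthm} follows.

\end{document}
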